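# Short Periods of Prym–Tyurin Varieties and Gonality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the shortest period of a complex torus in terms of a curve mapping to it. A Prym–Tyurin variety of dimension $g$ and exponent $\kappa$, coming from a curve of gonality $d$, has a non-zero period of squared length $O(\kappa\log(1+\min\{g,d\}))$. This replaces Bauer's square-root bound for Prym varieties and Lazarsfeld's linear bound for $d$-gonal Jacobians by bounds of the optimal order.

## 1 Introduction

A *principally polarized abelian variety* (p.p.a.v.) is a complex torus $X=V/\Lambda$ with a positive definite Hermitian form on $V$ whose imaginary part is integral and unimodular on $\Lambda$. The squared length of its shortest period is
$$m(X)=\min_{\lambda\in\Lambda\setminus\{0\}}|\lambda|^2 .$$
Buser and Sarnak [BS] showed that $m(X)$ can be of order $g=\dim X$, while a Jacobian satisfies $m\le\frac3\pi\log(4g+3)$. They also showed that the order $\log g$ is attained by Jacobians, and that $m$ is bounded on hyperelliptic Jacobians. Muetzel [Mu] and Balacheff, Parlier and Sabourau [BPS] extended the logarithmic bound to further successive minima of Jacobians. These proofs use short geodesics and their collars.

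The next classes after Jacobians are the Prym and Prym–Tyurin varieties. They contain a curve whose class is $\kappa$ times the minimal class, where $\kappa$ is the *exponent*. The problem treated here is to find how short a period such a curve forces.

Earlier answers came from algebraic geometry. Lazarsfeld [La] compared $m(X)$ with the Seshadri constant and deduced $m\le 4d/\pi$ for the Jacobian of a $d$-gonal curve. By the same route, Bauer [Ba, Corollary 4] obtained $m\le\frac4\pi\sqrt{2g-2}$ for Prym varieties of dimension $g$, together with a bound linear in the gonality. For recent work on degrees of curves in abelian varieties, see Alvarado [Al] and Engel and Schreieder [ES].

Our main result, Theorem 4.1, applies to every non-constant map from a compact Riemann surface to a complex torus. It gives the following upper bounds for $m(X)$.

| $X$ | Earlier bound | Theorem 4.1 |
|---|---|---|
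| Prym variety of dimension $g$ | $\frac4\pi\sqrt{2g-2}$ | $(\frac4\pi+o(1))\log g$ |
| Jacobian of a $d$-gonal curve | $\frac4\pi d$ | $(\frac2\pi+o(1))\log d$ |
| Prym–Tyurin variety of exponent $\kappa$ | | $(\frac2\pi+o(1))\,\kappa\log\min\{g,d\}$ |

The bounds do not involve the genus of the curve. Theorem 4.4 treats the first $g$ successive minima. The appendix shows that the order $\kappa\log g$ is optimal for curves of $\kappa$ times the minimal class, for all $\kappa\le g^{1-\varepsilon}$. We do not know whether the leading constants are optimal.

The method is to cut a piece of the curve into flat cylinders along the level lines of a Green function. A holomorphic differential without periods has no constant Fourier mode on any cylinder, so it decays exponentially. This limits how far the curve can travel in $V$ before a period appears.

**Note.** For a holomorphic function $\psi$ we put $dA_\psi=\frac i2\,d\psi\wedge d\bar\psi$. For a map to a Hermitian vector space or a flat torus, we sum over orthonormal coordinates. The Laplacian is regarded as a $2$-form, so $\Delta|\psi|^2=4\,dA_\psi$. A *bordered surface* is a compact connected region, with non-empty smooth real-analytic boundary, in a Riemann surface. Holomorphic maps on it are assumed to extend to a neighbourhood.

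## 2 Holomorphic functions on bordered surfaces

### 2.1 Decomposition into cylinders

Let $B$ be a bordered surface and $o$ an interior point. Let $u$ be the Green function, normalised by $u=-\log|z|+O(1)$ at $o$, and let $\omega$ be the harmonic measure of $\partial B$ seen from $o$. For a scalar or vector-valued holomorphic map $\psi$ with $\psi(o)=0$, Green's formula gives
$$Q_B(\psi):=2\int_Bu\,dA_\psi=\pi\int_{\partial B}|\psi|^2\,d\omega. \tag{2.1}$$

Put $B_\tau=\{u>\tau\}$. This set contains $o$ and is connected, by the maximum principle. The function $u$ has finitely many critical values, and between them $B$ is a union of flat cylinders with holomorphic coordinate $-u+i\theta$. At a regular level $\tau$, the boundary of $B_\tau$ consists of circles of $\theta$-lengths $F_1,\dots,F_r$. Their sum is the flux of $u$:
$$F_1+\dots+F_r=2\pi. \tag{2.2}$$
In particular $\int_{\{u\le\tau\}}|\nabla u|^2=2\pi\tau$.

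For a scalar $\psi$, put $A_\psi(\tau)=\int_{B_\tau}dA_\psi$. On the $j$-th circle expand $\psi=\sum_\nu c_{j,\nu}e^{i\nu\theta}$, where $\nu\in(2\pi/F_j)\mathbf Z$. Stokes' theorem and the cylinder coordinates give
$$A_\psi(\tau)=\frac12\sum_{j,\nu}F_j\,\nu\,|c_{j,\nu}|^2,\qquad
-A_\psi'(\tau)=\int_{\partial B_\tau}|\partial_\theta\psi|^2d\theta=\sum_{j,\nu}F_j\,\nu^2|c_{j,\nu}|^2. \tag{2.3}$$

The next lemma counts frequencies on the circles, in the spirit of the Steklov inequalities of Hersch, Payne and Schiffer [HPS].

**Lemma 2.1.** *Let $W$ be an $n$-dimensional space of holomorphic functions on $B$ vanishing at $o$. Let $A(\tau)$ be the positive definite Hermitian form $\psi\mapsto A_\psi(\tau)$ on $W$. Then*
$$\det A(\tau)\le e^{-n(n+1)\tau}\det A(0).$$

*Proof.* Fix a regular level and an integer $1\le k\le n$. The $j$-th circle carries fewer than $kF_j/2\pi$ frequencies with $0<\nu<k$. By (2.2), there are at most $k-1$ such pairs $(j,\nu)$ in all.

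Hence every $k$-dimensional subspace of $W$ contains some $\psi\neq0$ whose coefficients at these pairs vanish. All other frequencies satisfy $\nu^2\ge k\nu$, so (2.3) gives $-A'_\psi\ge2kA_\psi$. By the min-max principle, the $k$-th smallest eigenvalue of $-A'$ relative to $A$ is at least $2k$. Summing over $k$, we get $-(\log\det A)'\ge n(n+1)$. Since $A$ is continuous at the critical levels, integration proves the claim. ∎

### 2.2 Growth theorem (mean version)

Let $V$ be a Hermitian space of dimension $g$, and let $\Phi:B\to V$ be holomorphic with $\Phi(o)=0$. Denote by $\alpha_1\ge\dots\ge\alpha_g\ge0$ the eigenvalues of the Hermitian form $\ell\mapsto\int_BdA_{\ell\circ\Phi}$ on $V^*$.

**Theorem 2.2.** *We have*
$$Q_B(\Phi)\le\sum_{k=1}^g\frac{\alpha_k}{k}.$$
*In particular, if $\alpha_1\le\kappa$ and $\sum_k\alpha_k\le n\kappa$ for a real number $n\ge1$, then*
$$Q_B(\Phi)\le\kappa(1+\log n). \tag{2.4}$$

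*Proof.* Choose orthonormal coordinates which diagonalise the form. Discard those with $\alpha_k=0$, since the corresponding components of $\Phi$ vanish. Write the other components as $\sqrt{\alpha_k}\,\eta_k$. The $\eta_k$ are orthonormal for $A(0)$.

Fix $j$ and $\tau$. Let $s_1\ge\dots\ge s_j>0$ be the eigenvalues of $A(\tau)$ relative to $A(0)$ on the span of $\eta_1,\dots,\eta_j$, and put $t_k=e^{-2k\tau}$. Lemma 2.1, applied to the span of the first $i$ eigenvectors, gives $\sum_{k\le i}\log(t_k/s_k)\ge0$ for every $i\le j$. Summation by parts then yields
$$\sum_{k\le j}(t_k-s_k)\ge\sum_{k\le j}s_k\log(t_k/s_k)\ge0 .$$
Thus $\sum_{k\le j}A_{\eta_k}(\tau)\le\sum_{k\le j}e^{-2k\tau}$. As $Q_B(\eta)=2\int_0^\infty A_\eta(\tau)\,d\tau$, we obtain
$$\sum_{k\le j}Q_B(\eta_k)\le\sum_{k\le j}\frac1k\qquad\text{for every }j.$$
A second summation by parts gives $Q_B(\Phi)=\sum\alpha_kQ_B(\eta_k)\le\sum\alpha_k/k$.

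For (2.4), put $n_0=\lfloor n\rfloor$. The last sum is at most
$$\kappa\Big(\sum_{k\le n_0}\frac1k+\frac{n-n_0}{n_0+1}\Big)\le\kappa(1+\log n).\qquad∎$$

**Remark.** If $|\Phi|=R$ on $\partial B$, the theorem reads $\pi R^2\le\sum\alpha_k/k$. This refines Lelong's inequality $\pi R^2\le\sum\alpha_k$. A different refinement is due to Alexander, Taylor and Ullman [ATU]. For every choice of the $\alpha_k$, equality holds for the map of the unit disc with components $\sqrt{\alpha_k/(\pi k)}\,z^k$.

### 2.3 Growth theorem (pointwise version)

The constant $2/\pi$ requires an estimate which uses only one side of a line. Its proof combines two classical tools: Carleman's differential inequality (see [GM, Appendix G]) and the subharmonicity of Nevanlinna's counting function.

**Theorem 2.3.** *Let $\psi$ be a holomorphic function on $B$ with $\psi(o)=0$ and $\int_BdA_\psi\le b$. For $\delta>0$ put*
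$$\sigma=\int_{B_\delta\cap\{\operatorname{Re}\psi>0\}}dA_\psi .$$
*Then every point $q$ with $u(q)\ge\delta$ satisfies*
$$\operatorname{Re}\psi(q)\le2\sqrt b+\sqrt{\frac\sigma\pi\log^+\frac\pi\delta}\,.$$

*Proof.* By scaling, assume $b=1$. Approximating $\delta$ from below, assume that it is a regular value of $u$. Write $\psi=s+it$. There is nothing to prove unless $s(q)>2$, so we assume this too.

(i) We claim that $u\le\pi/2$ on $\{s\ge1\}$. Let $s(q')\ge1$, and let $0<\tau<u(q')$ be a regular level. For $0<c<1$, the set $\{s=c\}$ meets the connected set $B_\tau$. Since $\psi$ is open, the maximum and the minimum of $t$ on $\{s=c\}\cap\overline{B_\tau}$ are attained at two distinct points of $\partial B_\tau$. Hence $\int_{\partial B_\tau}|ds|\ge2$.

By (2.2), (2.3) and the Cauchy–Schwarz inequality, $-A'_\psi(\tau)\ge2/\pi$. Integration in $\tau$ gives $1\ge2u(q')/\pi$, as claimed.

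(ii) Put $v=\max\{u-\delta,0\}$ and $E(c)=\int_{\{s>c\}}|\nabla v|^2$ for $c\ge1$. By (i), $E(1)\le\pi^2$. The function $E$ is absolutely continuous, and it is positive for $c<s(q)$.

For all but finitely many $c$, the set $\{s=c\}\cap\overline{B_\delta}$ is a finite union of arcs, and $v$ vanishes at their ends. There are no closed curves, because $t$ is strictly monotone along a regular level line of $s$. Let $\Theta(c)$ be the total $t$-length of these arcs. Use $(s,t)$ as local coordinates, and take $L^2$-norms along the arcs. Green's formula and Wirtinger's inequality give
$$E(c)=-\int_{\{s=c\}}v\,v_s\,|dt|\le\frac{\Theta(c)}\pi\|v_t\|\,\|v_s\|\le-\frac{\Theta(c)}{2\pi}E'(c).$$
Put $c_0=s(q)-1$. Since $\int_1^{c_0}\Theta\le\sigma$, we have $\int_1^{c_0}\Theta^{-1}\ge(c_0-1)^2/\sigma$. Therefore
$$E(c_0)\le\pi^2\exp\big(-2\pi(c_0-1)^2/\sigma\big). \tag{2.5}$$

(iii) The function $u$, extended by zero, is subharmonic away from $o$. Its direct image $N(w)=\sum_{\psi(x)=w}u(x)$, counted with multiplicity, is thus subharmonic on $\mathbf C\setminus\{0\}$. Let $D$ be the unit disc centred at $\psi(q)$. Since $N(\psi(q))\ge\delta$,
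$$\pi\delta\le\int_DN=\int_{\psi^{-1}(D)}u\,dA_\psi\le\delta+\int_{c_0}^{c_0+2}\Big(\int_{\{s=c\}}v\,|dt|\Big)dc .$$
By Stokes' theorem, the inner integral equals $|\int_{\{s>c\}}dv\wedge dt|$. This is at most $E(c_0)^{1/2}$, because $\int_B|\nabla t|^2\le1$. Hence $(\pi-1)\delta\le2E(c_0)^{1/2}$, and so $\delta^2\le E(c_0)$. Together with (2.5), this gives $(s(q)-2)^2\le\frac\sigma\pi\log\frac\pi\delta$. ∎

## 3 Curves in complex tori

From now on, $X=V/\Lambda$ is a complex torus of dimension $g$ with any Hermitian norm on $V$, and $m=m(X)$ is defined as before. Let $C$ be a compact connected Riemann surface and $\varphi:C\to X$ a non-constant holomorphic map. For $\ell\in V^*$, the form $dA_{\ell\circ\varphi}$ is well defined on $C$.

**Definition 3.1.** The *exponent* of $\varphi$ is
$$\kappa=\max_{|\ell|=1}\int_CdA_{\ell\circ\varphi}.$$
We call $\varphi$ *isotropic* if this integral equals $\kappa$ for every unit $\ell$.

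Clearly $\int_CdA_\varphi\le g\kappa$. If $X$ is a p.p.a.v. with polarization class $\xi$, then $\xi$ is represented by the flat Kähler form, and $X$ has volume one. It follows that $\varphi$ is isotropic of exponent $\kappa$ exactly when
$$\varphi_*[C]=\kappa\,\frac{\xi^{g-1}}{(g-1)!}. \tag{3.1}$$

### 3.1 Examples

**Example (I).** The Abel–Jacobi map satisfies (3.1) with $\kappa=1$, by Poincaré's formula.

**Example (II).** A p.p.a.v. $X$ is a *Prym–Tyurin variety of exponent $\kappa$* for $C$ if it is an abelian subvariety of the Jacobian of $C$ on which the theta class restricts to $\kappa\xi$. By Welters' criterion [BL, §12.2], the Abel–Prym map $C\to X$ then satisfies (3.1). The Prym variety of an unramified double cover $C\to C_0$ has exponent $2$ [BL, §12.3].

### 3.2 Choice of a bordered surface

Let
$$\tilde C=\{(x,z)\in C\times V\mid\varphi(x)=z\bmod\Lambda\}.$$
The first projection $p:\tilde C\to C$ is a possibly disconnected covering with group $\Lambda$. The second projection $\tilde\varphi:\tilde C\to V$ is proper. We write $dA$ for $dA_\varphi$ and for its pull-back. For a bordered surface $B\subset\tilde C$ with base point $o$, we always put $\Phi=\tilde\varphi-\tilde\varphi(o)$.

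**Lemma 3.2.** *Let $R>0$.*

(i) *For every $\rho<R^2$, there is a bordered surface $B\subset\tilde C$ with $|\Phi|<R$ on $B$ and $Q_B(\Phi)\ge\pi\rho$.*

(ii) *Let $f:C\to\mathbf P^1$ have degree $d$, and let $K>0$. For every $\rho<R^2/(1+R^2/K)$, there is such a surface $B$ which also satisfies $\int_{p(B)}dA\le21\,dK$.*

*Proof.* (i) Take any $o$, put $h=R^2-|\Phi|^2$, and let $\eta>0$ be a small regular value of $h$. Let $B$ be the component of $\{h\ge\eta\}$ containing $o$. By (2.1), $Q_B(\Phi)=\pi(R^2-\eta)$.

(ii) If $\int_CdA\le21dK$, use (i). Otherwise put $w=\pi dK/(2\log2)$, so that $9w<21dK$. The measure $\nu=f_*dA$ on $\mathbf C\subset\mathbf P^1$ is finite and has no atoms, and its mass exceeds $w$. So the infimum $r_0$ of the radii of open discs of mass at least $w$ is positive and finite.

Choose such a disc, with centre $z_0$ and radius $r<1.05\,r_0$. Let $D$ be the concentric disc of radius $2r$. After increasing $r$ slightly, $\partial D$ contains no critical value of $f$. Divide a square circumscribed about $D$ into nine equal squares. Each has circumradius $2\sqrt2\,r/3<r_0$, so $\nu(D)\le9w$.

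On $U=f^{-1}(D)$, solve $\Delta T=-4\,dA$ with $T=0$ on $\partial U$. The solution is positive and real-analytic in $U$. Its trace $f_*T$ is continuous, vanishes on $\partial D$ and satisfies $\Delta f_*T=-4\nu$. Thus
$$(f_*T)(z_0)=\frac2\pi\int_D\log\frac{2r}{|z-z_0|}\,d\nu(z)\ge\frac2\pi\,w\log2=dK .$$
The trace is a sum of $d$ values of $T$, so $M:=\max T\ge K$.

Let $o$ lie over a point where $T=M$. On $p^{-1}(U)$ put
$$h=\frac{R^2}{M}\,T\circ p-|\Phi|^2 ,$$
and define $B$ from $h$ as in (i). It is compact, $p(B)\subset U$, and $|\Phi|<R$ on $B$. We have $h(o)=R^2$ and $\Delta h=-4(1+R^2/M)\,dA$. Green's formula gives
$$\pi(R^2-\eta)=(1+R^2/M)\,Q_B(\Phi),$$
which proves the claim for small $\eta$. ∎

## 4 Short periods

### 4.1 Main theorem

**Theorem 4.1.** *Let $\varphi:C\to X$ be a non-constant holomorphic map of exponent $\kappa$ to a complex torus of dimension $g$. Let $d$ be the gonality of $C$, and put $y=m(X)/\kappa$. Then*
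$$y-10\,y^{2/3}\le\frac2\pi\log\min\{g,d\}. \tag{4.1}$$
*Moreover,*
$$y\le\frac4\pi(1+\log g),\qquad\text{and}\qquad d\ge\frac{e^{\pi y/4}}{31\,y^2}\quad\text{if }y\ge1. \tag{4.2}$$

Inequality (4.1) gives the table in the introduction, with error terms independent of $\kappa$. The inequalities (4.2) are stronger for moderate values of $y$.

**Corollary 4.2.** *Every Prym variety of dimension $g$ satisfies $m\le\frac8\pi(1+\log g)$. The supremum of $m$ over Prym varieties of dimension $g\ge2$ has exact order $\log g$.*

*Proof.* The upper bound is (4.2) with $\kappa=2$. For the lower bound, every Jacobian of dimension $g$ is a limit of Prym varieties of dimension $g$, by Wirtinger's construction (see [Be]). Since $m$ is continuous, the lower bound for Jacobians [BS, (1.13)] applies. ∎

#### 4.1.1 Proof of the explicit bounds

Take $R^2=m/4$ in Lemma 3.2. Two points of $B$ over the same point of $C$ differ by a period of length less than $2R$, so they coincide. Thus $p$ is injective on $B$, and in Theorem 2.2 we have $\alpha_1\le\kappa$ and $\sum\alpha_k=\int_{p(B)}dA$.

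Part (i) of the lemma and (2.4) with $n=g$ give $\pi m/4\le\kappa(1+\log g)$.

Suppose that $y\ge1$, and use part (ii) with $K=\pi R^4/\kappa$. Then
$$\frac{R^2}{1+R^2/K}\ge R^2-\frac\kappa\pi,\qquad n:=\frac{21dK}\kappa=\frac{21\pi}{16}\,d\,y^2\ge1 .$$
Now (2.4) gives $\pi y/4\le2+\log n$. Since $21\pi e^2/16<31$, this proves (4.2). ∎

#### 4.1.2 Surfaces which overlap themselves

For (4.1) we take $R^2$ close to $m/2$. Then $p$ need not be injective on $B$, and we examine the first level of $u$ at which an overlap occurs.

**Lemma 4.3.** *Let $\mu>1$, $n\ge1$ and $R^2=(1-1/\mu)\,m/2$. Suppose that $|\Phi|<R$ on $B$ and that $\int_{p(B)}dA\le n\kappa$. Then, with $L=\log(\pi n)$,*
$$\min\Big\{m,\ \frac2\pi Q_B(\Phi)\Big\}\le\kappa\Big(\sqrt{2L/\pi}+4\sqrt\mu\Big)^2 .$$

*Proof.* We first bound the overlap by Rankin's argument [Ra]. Let $z_1,\dots,z_k$ be the values of $\Phi$ on a fibre of $p|_B$. Then
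$$\tfrac12k(k-1)\,m\le\sum_{i<j}|z_i-z_j|^2\le k^2R^2,$$
so $k\le\mu$. Hence $\int_BdA\le\mu n\kappa$, and $\int_BdA_{\ell\circ\Phi}\le\mu\kappa$ for every unit $\ell$. We shall apply Theorem 2.3 with $b=\mu\kappa$.

(a) *The map $p$ is injective on $B_{1/n}$.* Put $\delta=1/n$. For every unit $\ell$, the function $\ell\circ\Phi$ has $\sigma\le\kappa$. Therefore
$$|\Phi|\le r:=\sqrt{\kappa L/\pi}+2\sqrt{\mu\kappa}\qquad\text{on }B_\delta .$$
For a regular level $\tau>\delta$, the function $u-\tau$ is the Green function of $\overline{B_\tau}$. Applying (2.1) there and letting $\tau\to\delta$, we get $2\int_{B_\delta}(u-\delta)\,dA\le\pi r^2$. It follows that
$$Q_B(\Phi)\le\pi r^2+2\delta\int_BdA\le\pi r^2+2\mu\kappa\le\pi\Big(r+\sqrt{2\mu\kappa/\pi}\Big)^2 .$$
This gives the claim, because $\sqrt2\,(2+\sqrt{2/\pi})<4$.

(b) *The map $p$ is not injective on $B_{1/n}$.* Let $\delta\ge1/n$ be the supremum of the $\tau$ for which $p$ is not injective on $B_\tau$. It is finite, since $B_\tau$ shrinks to $o$. The map $p$ is injective on the open set $B_\delta$.

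Only finitely many periods have length at most $2R$. By compactness, there are therefore distinct points $q,q'$ with $p(q)=p(q')$ and $u(q),u(q')\ge\delta$. Then $\lambda=\Phi(q)-\Phi(q')$ is a non-zero period.

Choose a unit $\ell$ with $\ell(\lambda)=|\lambda|$. Apply Theorem 2.3 to $\ell\circ\Phi$ at $q$ and to $-\ell\circ\Phi$ at $q'$. The two areas $\sigma_+$ and $\sigma_-$ are integrals over disjoint subsets of $B_\delta$, so $\sigma_++\sigma_-\le\kappa$. Adding the two estimates, we obtain
$$\sqrt m\le|\lambda|\le4\sqrt{\mu\kappa}+(\sqrt{\sigma_+}+\sqrt{\sigma_-})\sqrt{L/\pi}\le4\sqrt{\mu\kappa}+\sqrt{2\kappa L/\pi}.\qquad∎$$

#### 4.1.3 Proof of the theorem

It remains to prove (4.1). Its left side is not positive for $y\le1000$, so assume $y>1000$. Put
$$\mu=y^{1/3},\qquad R^2=(1-1/\mu)\,m/2,\qquad K=\mu R^2,\qquad\rho=(1-1/\mu)^2\,m/2 .$$
Then $\rho<R^2/(1+R^2/K)$. Lemma 3.2(ii) provides a surface $B$ with $|\Phi|<R$ and
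$$\frac2\pi Q_B(\Phi)\ge(1-1/\mu)^2m,\qquad\int_{p(B)}dA\le\min\{g\kappa,\,21dK\}\le n\kappa,$$
where $n=11\,y^{4/3}\min\{g,d\}$. By Lemma 4.3,
$$\sqrt{\tfrac2\pi\log(\pi n)}\ge(1-1/\mu)\sqrt y-4\sqrt\mu=\sqrt y-5y^{1/6}>0 .$$
Squaring gives
$$\frac2\pi\log\min\{g,d\}+\frac2\pi\log(11\pi y^{4/3})\ge y-10y^{2/3}+25y^{1/3}.$$
Since $\log(11\pi y^{4/3})\le25y^{1/3}$, this proves (4.1). ∎

### 4.2 Successive minima

Let $m_k(X)$ be the least number $M$ such that the periods with $|\lambda|^2\le M$ span a real subspace of dimension at least $k$. For Jacobians, [BPS] gives $m_k=O(\varepsilon^{-1}\log g)$ when $k\le(1-\varepsilon)g$. The next theorem extends this to all Prym–Tyurin varieties.

**Theorem 4.4.** *If $\varphi$ is isotropic of exponent $\kappa$, then for $1\le k\le g$,*
$$m_k(X)\le\frac{16}\pi\cdot\frac{g}{g-k+1}\cdot\kappa\,(1+\log g).$$

*Proof.* Put $R^2=m_k/4$. Let $V'$ be the orthogonal complement of the complex span of the periods of length less than $2R$. Then $\dim_{\mathbf C}V'\ge g-k+1$. Let $\varphi'$ be the projection of $\tilde\varphi$ to $V'$, and put $dA'=dA_{\varphi'}$. By isotropy,
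$$\int_CdA=g\kappa,\qquad\int_CdA'\ge(g-k+1)\kappa .$$

For $x\in\tilde C$, let $D(x,r)$ be the component of $\{|\tilde\varphi-\tilde\varphi(x)|<r\}$ containing $x$. Let $G_r(x,\cdot)$ be its Green function with pole $x$, extended by zero. The kernel $G_r$ is lower semicontinuous and invariant under the diagonal action of $\Lambda$. The surfaces in the proof of Lemma 3.2(i) exhaust $D(x,r)$, so
$$2\int G_r(x,z)\,dA(z)=\pi r^2. \tag{4.3}$$

We claim that
$$2\int G_R(x,z)\,dA'(z)\le\kappa(1+\log g). \tag{4.4}$$
By the choice of $V'$, the map $\varphi'-\varphi'(x)$ descends to a non-constant holomorphic map $\Psi$ on $\Omega=p(D(x,R))$. In particular $\Omega$ is not compact.

Let $B\subset D(x,R)$ be a bordered surface with base point $x$. Choose a bordered surface $B'\subset\Omega$, with base point $p(x)$, whose interior contains $p(B)$. The harmonic function on $B'$ with boundary values $|\Psi|^2$ majorises $|\Psi|^2$. Pulling it back to $B$ and using (2.1) and (2.4), we get
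$$Q_B(\Psi\circ p)\le Q_{B'}(\Psi)\le\kappa(1+\log g).$$
Exhaustion proves (4.4).

If $x\in D(z,R/2)$, then $D(z,R/2)\subset D(x,R)$. The monotonicity and symmetry of Green functions therefore give $G_R(x,z)\ge G_{R/2}(z,x)$. Integrate this inequality over $(\tilde C\times\tilde C)/\Lambda$ against $2\,dA(x)\,dA'(z)$. By (4.3) and (4.4),
$$g\kappa\cdot\kappa(1+\log g)\ge(g-k+1)\kappa\cdot\frac{\pi R^2}4,$$
which is the assertion. ∎

**Remark.** There is no such bound for $k=g+1$. Indeed, $m_{g+1}$ is unbounded on products of $g$ elliptic curves, and these products are limits of Jacobians.

## Appendix A. Sharpness

We use two published results.

1. There is $c_0>0$ such that every genus $h\ge2$ has a Jacobian with $m\ge c_0\log h$ [BS, (1.13)].
2. A product of principally polarized Jacobians is a limit of Jacobians of smooth curves [Ho].

The rest is an averaging argument of Minkowski–Hlawka type.

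**Proposition A.1.** *There is an absolute constant $c>0$ with the following property. Let $0<\varepsilon<1$, let $g$ be large in terms of $\varepsilon$, and let $\kappa\le g^{1-\varepsilon}$ be a positive integer. Then there are a p.p.a.v. $X$ of dimension $g$, a smooth curve $C$ of genus $g$ and a map $\varphi:C\to X$ satisfying (3.1), such that*
$$m(X)\ge c\,\varepsilon\,\kappa\log g .$$

*Proof.* Put $h=\lfloor g^{\varepsilon/2}\rfloor$ and $m_0=c_0\log h$. Write $g=g_1+\dots+g_n$ with $h\le g_i<2h$. Choose Jacobians $V_i/\Lambda_i$ of dimension $g_i$ with $m\ge m_0$, and let $V/\Lambda$ be their product.

For an integer $2\le t\le\kappa$, let $N(t)$ be the number of $v=(v_i)\in\Lambda$ with $|v|^2<t^2m_0$. Put $k_i=\lfloor|v_i|/\sqrt{m_0}\rfloor$. Then $\sum k_i^2<t^2$, and there are at most $t^n\le t^{g/h}$ sequences $(k_i)$.

If $k_i=0$, then $v_i=0$. If $k_i\ge1$, packing balls of radius $\sqrt{m_0}/2$ leaves at most $(2k_i+3)^{2g_i}\le(1+24k_i^2)^{g_i}$ choices of $v_i$. The weighted inequality of arithmetic and geometric means gives
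$$N(t)\le t^{g/h}\big(1+48ht^2/g\big)^g .$$
Consequently, for large $g$,
$$\sum_{t=2}^\kappa t^{-g}N(t)\le\kappa\Big(g^{1/h}\Big(\frac12+\frac{48h\kappa}g\Big)\Big)^g<1. \tag{A.1}$$

Let $S\cong(\mathbf Z/\kappa)^g$ be the image of a standard Lagrangian summand of $\Lambda/\kappa\Lambda$ under a uniformly random symplectic automorphism. The symplectic group is transitive on the elements of any given order $t\mid\kappa$. Such an element therefore lies in $S$ with probability
$$t^{-g}\prod_{l\mid t,\ l\text{ prime}}(1+l^{-g})^{-1}\le t^{-g}.$$
A vector $v$ with $|v|^2<\kappa^2m_0$ whose class has order $t$ is of the form $(\kappa/t)v'$, with $v'\in\Lambda$ and $|v'|^2<t^2m_0$. By (A.1), some $S$ contains no non-zero class of such a vector. Let $\Lambda_S\subset\Lambda$ be the preimage of this $S$. Every non-zero vector of $\Lambda_S$, including those in $\kappa\Lambda$, has squared length at least $\kappa^2m_0$.

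Equip $V/\kappa^{-1}\Lambda_S$ with $\kappa$ times the original Hermitian form. Its imaginary part is integral because $S$ is isotropic for the symplectic form. It is unimodular because $[\kappa^{-1}\Lambda_S:\Lambda]=\kappa^g$. This p.p.a.v. has $m\ge\kappa m_0$.

Now replace $V/\Lambda$ by a nearby marked Jacobian $J(C)$, keeping the same $S$. By continuity, the resulting p.p.a.v. $X$ has $m(X)\ge\kappa m_0/2$. As the Hermitian form was multiplied by $\kappa$, the composite $C\to J(C)\to X$ is isotropic of exponent $\kappa$. Finally, $m_0\ge\frac13c_0\,\varepsilon\log g$ for large $g$. ∎

These curves have gonality at most $(g+3)/2$. Hence the order of (4.1) is optimal in the dimension and in the gonality, and the linear dependence on $\kappa$ is optimal as well. The examples satisfy (3.1), but we do not claim that they are Prym–Tyurin varieties of exponent $\kappa$ in the strict sense of Example (II).
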